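\documentclass[letterpaper, DIV=11]{scrartcl}

\usepackage{amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cp}{\mathbb{C}_+}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\raggedright A short proof of delocalization for ultrametric random operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\minisec{Abstract} We give a short proof of the theorems of von Soosten and Warzel on H\"older continuous spectral measures and completely extended eigenfunctions in the ultrametric ensemble. It combines a lower tail bound for the local eigenvalue density with a Gr\"onwall inequality for an $L^p$-norm of the Green function. The argument covers the entire conjectured delocalized regime, needs no assumption on the density of states, and shows that the infinite-volume spectrum is purely absolutely continuous. We also recover the universality of the local statistics in its previously known range.
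\bigskip

\section{Introduction}\label{sec:introduction}
Proofs of delocalization for random operators with a spatial structure tend to be long. Extended states are known on tree graphs~\cite{Klein,AW} and for sufficiently wide band matrices~\cite{YY}, and they have recently been announced for the lattice Anderson model~\cite{OpenAI}. Hierarchical models in the tradition of Dyson~\cite{Dyson} offer a setting in which one may hope to isolate a simple mechanism. We consider the ultrametric ensemble of Fyodorov, Ossipov and Rodriguez~\cite{FOR}, a hierarchical version of the power-law random band matrices of~\cite{PRBM}.

Let $N_r = 2^r$, cut $\nn = \{1,2,\dots\}$ into consecutive blocks of length $N_r$, and call the first block $B_r$. The distance $d(x,y)$ is the least $r \geq 0$ for which $x$ and $y$ share such a block. Let $\Phi_{\infty,r}$ act on each block of length $N_r$ as an independent copy of the Gaussian Orthogonal Ensemble (GOE), normalized so that its entries have variances $(1+\delta_{xy})/N_r$. With independent layers $\Phi_{\infty,r}$, the ultrametric operator on $\ell^2(\nn)$ and its finite-volume version on $\ell^2(B_n)$ are
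\[
H = \sum_{r=0}^\infty \sqrt{t_r}\, \Phi_{\infty,r}, \qquad H_n = \sum_{r=0}^n \sqrt{t_r}\, \Phi_{n,r}, \qquad t_r = 2^{-(1+\epsilon)r},
\]
where $\Phi_{n,r} = 1_{B_n} \Phi_{\infty,r} 1_{B_n}$ and $\epsilon > -1$. Almost surely, $H$ is essentially self-adjoint on the finitely supported functions (see Section~\ref{sec:proof}). We write $\mu_x$ for the spectral measure of the site vector $\delta_x$ with respect to $H$, and $\rho_n$ for the mean density of states of $H_n$.

A transition is predicted at $\epsilon = 0$~\cite{FOR,BS}. Von Soosten and Warzel proved localization of the eigenfunctions for $\epsilon > 0$ in~\cite{vSW18} and delocalization for $\epsilon \in (-1,-1/2)$ in~\cite{vSW}. The latter results concern \emph{bulk sets}, that is, closed intervals near which $\rho_n$ is bounded below uniformly for large $n$. Such intervals are necessarily compact, so the following two theorems contain Theorems~1.1 and~1.2 of~\cite{vSW}. The first one deals with the infinite volume.

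\begin{theorem}\label{thm:measures}
Let $\epsilon \in (-1,0)$. Almost surely, every $\mu_x$ is absolutely continuous with a density in $L^p_{\mathrm{loc}}(\rr)$ for all $p < \infty$. In particular, for each compact interval $W$ and each $\theta \in (0,1)$ there is an almost surely finite $C_x$ with
\[
\mu_x(E-\eta, E+\eta) \le C_x\, \eta^{1-\theta} \qquad (E \in W,\ \eta > 0).
\]
\end{theorem}

The second one says that the $\ell^2$-normalized eigenfunctions $\psi_\lambda$ of $H_n$ are spread over all of $B_n$.

\begin{theorem}\label{thm:eigenfunctions}
Let $\epsilon \in (-1,0)$, let $W$ be a compact interval, and let $\theta, q > 0$. For all large $n$,
\[
\pp\Big( \max_{\lambda \in W \cap \sigma(H_n)} \|\psi_\lambda\|_\infty \geq N_n^{-1/2+\theta} \Big) \le N_n^{-q}.
\]
\end{theorem}

Both the range $\epsilon \in [-1/2,0)$ and the existence of a bulk set were left open in~\cite{vSW}. We will see in Section~\ref{sec:green} that every compact interval is a bulk set.

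As in~\cite{vSW}, the starting point is the recursion
\begin{equation}\label{eq:recursion}
H_r = H_{r-1} \oplus H_{r-1}' + \sqrt{t_r}\, \Phi_{r,r},
\end{equation}
in which $H_{r-1}'$ is an independent copy of $H_{r-1}$. The idea of our proof is as follows. To leading order, adding $\sqrt{t}$ times an $N \times N$ GOE matrix changes a diagonal Green function $G(z)$ into $G(z + tS(z))$, where $S$ is the normalized trace of the resolvent~\cite{Pastur,Biane}. By Littlewood's subordination principle~\cite{Littlewood}, such a composition does not increase the $L^p$-norm of $\im G$ along a horizontal line. If $\im S$ is bounded below, the line may even be lowered at a constant speed. At height $\eta$, the fluctuations make the norm grow at a rate of order $1/(N\eta^2)$. The $r$-th layer can therefore be added at a height of order $t_r$, at the cost of a factor $1 + O(1/(N_r t_r)) = 1 + O(2^{\epsilon r})$. The product of these factors converges when $\epsilon < 0$.

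The local eigenvalue statistics are treated by the same reduction to the theorem of Landon, Sosoe and Yau~\cite{LSY} as in~\cite{vSW}, and here we do not enlarge the range of $\epsilon$. Fix $E \in \rr$, let $M(z) \in \cp$ be the unique solution of
\begin{equation}\label{eq:fc}
M(z) = \int \frac{\rho_{n-1}(\lambda)\, d\lambda}{\lambda - z - t_n M(z)}, \qquad z \in \cp,
\end{equation}
and let $\varrho_n = \pi^{-1} \im M(E+i0)$ be the density of this free convolution at $E$~\cite{Biane}. For $O \in C_c^\infty(\rr^k)$ and an $N \times N$ matrix with eigenvalues $\lambda_j$, put
\[
\Xi(O,\varrho) = \sum_{j_1, \dots, j_k \text{ distinct}} O\big( N\varrho\,(\lambda_{j_1} - E), \dots, N\varrho\,(\lambda_{j_k} - E) \big).
\]
We denote by $\Xi_{\mathrm{GOE}}(O)$ the large-$N$ limit of $\ee\, \Xi(O, 1/\pi)$ for the GOE at $E = 0$.

\begin{theorem}\label{thm:localstats}
Let $\epsilon \in (-1,-1/2)$, $E \in \rr$, $k \geq 1$ and $O \in C_c^\infty(\rr^k)$. Then the eigenvalues of $H_n$ satisfy $\ee\, \Xi(O,\varrho_n) \to \Xi_{\mathrm{GOE}}(O)$ as $n \to \infty$.
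\end{theorem}

This is Theorem~1.3 of~\cite{vSW}, with each $k$-point function normalized, as in~\cite{LSY}, by the $k$-th power of the corresponding density.

The closest earlier work is~\cite{vSW}, to which we owe the picture of layers that successively lift the spectral parameter. The proof given there follows the Green function along the random characteristics of~\cite{vSW19}. It requires stopping times, martingale inequalities, a grid of characteristics for each layer, an upper bound on $|S|$, and the propagation of a lower bound on $\im S$ from coarse to fine scales. Our proof of Theorems~\ref{thm:measures} and~\ref{thm:eigenfunctions} uses none of these, and no result of those papers. Integration over the energy replaces the characteristics, and the lower bound on $\im S$ is obtained directly on all scales. Power-law band matrices have recently been studied by Fan, Yang and Yin~\cite{FYY}. For the exponents corresponding to ours, they assume a bandwidth that grows with the volume and prove lower bounds on the localization length.

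We proceed from the general to the particular. Section~\ref{sec:local} bounds $\im S$ from below for a class of Gaussian matrices, and Section~\ref{sec:dbm} derives the Gr\"onwall inequality for a single GOE perturbation. The two are combined for the ultrametric ensemble in Section~\ref{sec:green}, and the three theorems are deduced in Section~\ref{sec:proof}. The letters $c, C$ stand for positive constants that may vary between lines and never depend on the size of the matrix or on $\eta$.

\section{Local Bounds for Gaussian Matrices}\label{sec:local}
Let $X$ be a real symmetric $N \times N$ matrix whose entries $X_{xy}$, $x \le y$, are independent centered Gaussians with variances $v_{xy} = v_{yx} > 0$. Suppose that for some $s \in (0,1)$ and $L < \infty$,
\begin{equation}\label{eq:profile}
v_{xx} \geq 1 \qquad \text{and} \qquad \sum_y v_{xy}^s \le L \qquad \text{for all } x.
\end{equation}
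We write $S(z) = N^{-1} \tr (X-z)^{-1}$ and let $\rho$ be the mean density of states of $X$.

\begin{theorem}\label{thm:lower}
For every compact interval $W$ there is $c > 0$, depending only on $W$, $s$ and $L$, such that
\begin{enumerate}
\item $\rho \le 1$ on $\rr$ and $\rho \geq c$ on $W$;
\item $\pp\big( \im S(E+i\eta) < c \big) \le e^{-cN\eta}$ for all $E \in W$ and $\eta \in (0,1]$.
\end{enumerate}
\end{theorem}

We will differentiate an exponential moment of $\im S$, as was done for the upper tail in~\cite[Theorem~2.2]{vSW}. The lower tail calls for a lower bound on the density of states. Such bounds for the Anderson model are due to Wegner~\cite{Wegner} and Hislop and M\"uller~\cite{HM}. Ours comes from a fractional moment in the spirit of~\cite{AM}; for related weighted estimates see~\cite{AENSS,JS}.

We first recall spectral averaging. Let $Y$ be a real symmetric matrix, let $Y^{(x)}$ be the minor without row and column $x$, and let $h = (Y_{yx})_{y \neq x}$. The Schur complement formula reads
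\[
\langle \delta_x, (Y-z)^{-1} \delta_x \rangle = \frac{1}{Y_{xx} - z - \Sigma_x(z)}, \qquad \Sigma_x(z) = \langle h, (Y^{(x)} - z)^{-1} h \rangle.
\]
Average the imaginary part over $Y_{xx}$ alone, using a bounded continuous probability density $q$. The result is $\pi$ times the Poisson integral of $q$ at $z + \Sigma_x(z) \in \cp$. Letting $\im z \downarrow 0$, we see that the averaged spectral measure of $\delta_x$ is
\begin{equation}\label{eq:averaging}
q\big(\lambda + \Sigma_x(\lambda)\big)\, d\lambda.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $E \in W$ and $\eta \in (0,1]$, and set
\[
Z = N\eta \im S(E+i\eta) = \tr g(X), \qquad g(\lambda) = \frac{\eta^2}{(\lambda-E)^2 + \eta^2}.
\]
For $\beta \in [0,1]$, let $\pp_\beta$ be the probability measure proportional to $e^{-\beta Z}\, d\pp$. By interlacing, the numbers of eigenvalues of $X$ and $X^{(x)}$ in any interval differ by at most one. Since $0 \le g \le 1$ and the superlevel sets of $g$ are intervals, $|Z - \tr g(X^{(x)})| \le 1$. Thus $Z$ varies by at most $2$ when row and column $x$ are changed. Consequently:
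\begin{itemize}
\item[$(*)$] Under $\pp_\beta$, the conditional density of any set of entries of one row, given all other entries, is continuous and lies between $e^{-2}$ and $e^2$ times their Gaussian density.
\end{itemize}

Fix $x$ and $\lambda \in \rr$, and form $\Sigma_x(\lambda)$ from $X$. To bound it, we introduce
\[
K = \Lambda^{-1} (X^{(x)} - \lambda) \Lambda^{-1}, \qquad \xi = \Lambda^{-1} h, \qquad \Lambda = \operatorname{diag}\big(\sqrt{v_{xy}}\big)_{y \neq x}.
\]
By $(*)$, the conditional density of $K_{yy} = (X_{yy} - \lambda)/v_{xy}$ is at most $C v_{xy}$. By~\eqref{eq:averaging}, the $\pp_\beta$-averaged spectral measure of $\delta_y$ for $K$ is then a probability measure with density at most $C v_{xy}$. So $K$ is almost surely invertible and
\[
\ee_\beta \langle \delta_y, |K|^{-s} \delta_y \rangle \le C v_{xy} \int_{|\tau| \le 1/v_{xy}} |\tau|^{-s}\, d\tau + v_{xy}^s \le C v_{xy}^s.
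\]
Now $\Sigma_x(\lambda) = \langle \xi, K^{-1} \xi \rangle$, and under $\pp$ the vector $\xi$ is standard Gaussian and independent of $X^{(x)}$. Applying $(*)$ to $\xi$ gives $\ee_\beta\big[ |\Sigma_x(\lambda)| \,\big|\, X^{(x)} \big] \le e^2 \tr |K|^{-1}$. Jensen's inequality and the subadditivity of $\tau \mapsto \tau^s$ yield
\[
\ee_\beta |\Sigma_x(\lambda)|^s \le C\, \ee_\beta \big( \tr |K|^{-1} \big)^s \le C\, \ee_\beta \tr |K|^{-s} \le C \sum_y v_{xy}^s \le C.
\]
Hence $\pp_\beta(|\Sigma_x(\lambda)| \le C) \geq 1/2$ for a suitable $C$.

Let $\gamma_x$ be the Gaussian density of $X_{xx}$, whose variance lies in $[1, L^{1/s}]$. By $(*)$ and~\eqref{eq:averaging}, the $\pp_\beta$-averaged spectral measure of $\delta_x$ for $X$ has density at least
\[
e^{-2}\, \ee_\beta\, \gamma_x\big(\lambda + \Sigma_x(\lambda)\big) \geq c_0 > 0 \qquad \text{whenever } \dist(\lambda, W) \le 1.
\]
For $\beta = 0$ the density equals $\ee\, \gamma_x(\lambda + \Sigma_x(\lambda)) \le 1$, and averaging over $x$ proves the first assertion. For the second, note that $g \geq 1/2$ on $[E-\eta, E+\eta]$. Therefore
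\[
-\frac{d}{d\beta} \log \ee\, e^{-\beta Z} = \ee_\beta Z = \sum_x \ee_\beta \langle \delta_x, g(X) \delta_x \rangle \geq c_0 N \eta.
\]
Integrating over $\beta \in [0,1]$ gives $\ee\, e^{-Z} \le e^{-c_0 N\eta}$, so $\pp(Z < c_0 N\eta/2) \le e^{-c_0 N\eta/2}$.
\end{proof}

\section{A Gr\"onwall Inequality for Dyson Brownian Motion}\label{sec:dbm}
Theorem~\ref{thm:lower} applies only in bounded energy windows, so we need a local form of Littlewood's principle. Fix a compact interval $W$ and $a \in (0,1/2]$, and define
\[
\ell(z) = \im z - a \dist(\re z, W)^2, \qquad D = \{\ell > 0\}, \qquad \varphi = (e^\ell - 1)_+.
\]
The domain $D$ has the flat bottom $W$ and parabolic sides. Its lower part $Q = \overline{D} \cap \{\im z \le a\}$ is compact, and $\dist(\re z, W) \le 1$ on $Q$. We regard a complex function $b$ as the planar vector field $(\re b, \im b)$.

\begin{lemma}\label{lem:weight}
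The distribution $\nu = \Delta \varphi$ is a positive, locally finite measure supported in $\overline{D}$, and it dominates the one-dimensional Lebesgue measure on $W$. Let $b$ be holomorphic and let $u$ be real and $C^3$ in a neighborhood of $\overline{D}$, with $u = 0$ for $\im z \geq a$. Then
\begin{equation}\label{eq:green}
\int b \cdot \nabla u \; d\nu = -\int_Q e^\ell\, (b \cdot \nabla \ell)\, \Delta u \; d^2z.
\end{equation}
\end{lemma}
\begin{proof}
The function $\ell$ has a Lipschitz gradient, with $|\nabla \ell| \geq 1$ and $\Delta \ell \geq -2a \geq -1$. Hence $\Delta e^\ell = e^\ell (|\nabla \ell|^2 + \Delta \ell) \geq 0$, and $\varphi = \max\{e^\ell, 1\} - 1$ is subharmonic. For $\re z \in W$ we have $\varphi = (e^{\im z} - 1)_+$, whose vertical derivative jumps by one across $W$. This proves the claims about $\nu$.

After multiplying $u$ by a cutoff equal to one near $Q$, we may assume that it has compact support. Since $\Delta = 4\partial\bar\partial$ and $\bar\partial b = 0$,
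\[
\Delta (b \cdot \nabla u) = 2 \re \Delta(b\, \partial u) = 2 \re \partial (b\, \Delta u) = \dv (b\, \Delta u).
\]
The left side of~\eqref{eq:green} is therefore $\int \varphi \dv(b\, \Delta u)\, d^2z$. One integration by parts, with $\nabla \varphi = 1_D\, e^\ell\, \nabla \ell$, gives the right side.
\end{proof}

Fix $p \geq 4$ and let $\chi(f) = (f - 1/a)_+^p$. For a real symmetric matrix $X$ with Green function $G(w) = \langle \delta_1, (X-w)^{-1} \delta_1 \rangle$ and for $\eta > 0$, we define
\[
F(X,\eta) = 1 + \int u \, d\nu, \qquad u(z) = \chi\big( \im G(z + i\eta) \big).
\]
Because $\im G(w) \le 1/\im w$, the function $u$ vanishes for $\im z + \eta \geq a$. In particular, only $Q$ contributes to the integral.

Let $\Phi$ be an $N \times N$ GOE matrix, let $A$ be a real symmetric random matrix independent of $\Phi$, and write $S_t$ for the normalized trace of the resolvent of $A + \sqrt{t}\,\Phi$.

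\begin{proposition}\label{prop:gronwall}
Let $\eta(t) = \eta(0) - at$ and $J(t) = \ee F(A + \sqrt{t}\,\Phi, \eta(t))$. For $t > 0$ with $\eta(t) > 0$,
\[
J'(t) \le \frac{C}{N\eta(t)^2}\, J(t) + \frac{C}{\eta(t)^{p+2}}\, \sup_w\, \pp\big( \im S_t(w) < 9a \big).
\]
The supremum is over $\dist(\re w, W) \le 1$ and $\eta(t) \le \im w \le 1$ (it is zero if $\eta(t) > 1$), and $C$ depends only on $W$, $a$ and $p$.
\end{proposition}
\begin{proof}
Fix $z \in \overline{D}$ and abbreviate $\eta = \eta(t)$, $w = z + i\eta$, $R = (A + \sqrt{t}\,\Phi - w)^{-1}$, $S = S_t(w)$ and $f = \im G(w)$. Let $\partial_\Psi$ be the derivative in the direction of an independent GOE matrix $\Psi$. Gaussian integration by parts gives
\[
\frac{d}{dt}\, \ee\, u(z) = \ee \Big[ \chi'(f) \im \big( -iaG' + \tfrac12 \ee_\Psi \partial_\Psi^2 G \big) + \tfrac12 \chi''(f)\, \ee_\Psi (\partial_\Psi f)^2 \Big],
\]
where $-iaG'$ accounts for the motion of $\eta$. All these terms are bounded as long as $\eta$ stays away from zero. We have $\partial_\Psi R = -R\Psi R$ and $\ee_\Psi \Psi R \Psi = S + R/N$. Together with $\|R\delta_1\|^2 \le f/\eta$, this shows that
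\[
\big| \tfrac12 \ee_\Psi \partial_\Psi^2 G - SG' \big| = \frac{|\langle \delta_1, R^3 \delta_1 \rangle|}{N} \le \frac{f}{N\eta^2},
\qquad
\ee_\Psi |\partial_\Psi G|^2 = \frac{2\|R\delta_1\|^4}{N} \le \frac{2f^2}{N\eta^2}.
\]
Put $b(z) = S_t(z+i\eta) - ia$. By the Cauchy--Riemann equations, $\chi'(f) \im (bG') = b \cdot \nabla u$. Moreover, $f\chi'(f) + f^2\chi''(f) \le C(1+u) 1_Q$ on $\overline{D}$. Integrating against $\nu$, we arrive at
\begin{equation}\label{eq:drift}
J'(t) \le \ee \int b \cdot \nabla u \; d\nu + \frac{C}{N\eta^2}\, J(t).
\end{equation}

We evaluate the first term by~\eqref{eq:green}. Since $f$ is harmonic in $z$,
\[
0 \le \Delta u = \chi''(f)\, |G'|^2 \le p^2 \eta^{-p-2},
\]
and $\Delta u = 0$ for $\im w \geq a$. On $D$, the horizontal derivative of $\ell$ has modulus at most $2\sqrt{a \im z}$. The Cauchy--Schwarz inequality gives $|S|^2 \le N^{-1} \tr R^*R \le \im S/\im z$. Therefore
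\[
b \cdot \nabla \ell \geq \im S - a - 2\sqrt{a \im S} = \big( \sqrt{\im S} - \sqrt{a} \big)^2 - 2a \geq -2a\, 1_{\{\im S < 9a\}}.
\]
The first term in~\eqref{eq:drift} is thus at most $C\eta^{-p-2} \int_Q 1_{\{\im w \le a\}}\, \pp(\im S_t(w) < 9a)\, d^2z$, which completes the proof.
\end{proof}

\section{Green Function Estimates for the Ultrametric Ensemble}\label{sec:green}
The recursion~\eqref{eq:recursion} is interpolated by
\[
H_r(t) = H_{r-1} \oplus H_{r-1}' + \sqrt{t}\, \Phi_{r,r}, \qquad 0 < t \le t_r.
\]
These matrices, and also $H_0$, have variances $v_{xx} \geq 2$ and $0 < v_{xy} \le 4 \cdot 2^{-(2+\epsilon) d(x,y)}$. At most $2^j$ sites lie at distance $j$ from a given site. Since $\epsilon > -1$, condition~\eqref{eq:profile} therefore holds for any fixed $s \in (1/(2+\epsilon), 1)$, with $L$ independent of $r$ and $t$. In particular, the first part of Theorem~\ref{thm:lower} shows that every compact interval is a bulk set.

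Theorems~\ref{thm:measures} and~\ref{thm:eigenfunctions} both rest on the next bound for $G_n(x,z) = \langle \delta_x, (H_n - z)^{-1} \delta_x \rangle$.

\begin{theorem}\label{thm:Lp}
Let $\epsilon \in (-1,0)$, $p \geq 4$ and $\alpha > 0$, and let $W$ be a compact interval. There is $C < \infty$ such that
\[
\ee \int_W \big( \im G_n(x, E+i\eta) \big)^p \, dE \le C
\]
for all $n \geq 0$, $x \in B_n$ and $\eta \geq N_n^{-1+\alpha}$.
\end{theorem}
\begin{proof}
The isometries of $(B_n,d)$ act transitively and preserve the law of $H_n$, so we may take $x = 1$. We may also assume $\alpha \le -\epsilon$. Let $c$ be the constant of Theorem~\ref{thm:lower} for the matrices $H_r(t)$ and the interval $W + [-1,1]$. We use Section~\ref{sec:dbm} with $a = \min\{c/9, 1/2\}$ and set
\[
\eta_r = \eta + a \sum_{j=r+1}^n t_j, \qquad J_r = \ee F(H_r, \eta_r), \qquad 0 \le r \le n.
\]
Since $t_{r+1} \geq \frac12 N_r^{-1-\epsilon}$ and $\eta_n = \eta$, we have
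\begin{equation}\label{eq:heights}
\eta_r \geq \frac{a}{2}\, N_r^{-1+\alpha} \qquad \text{for all } 0 \le r \le n.
\end{equation}

For $1 \le r \le n$, apply Proposition~\ref{prop:gronwall} to $H_r(t)$ with $\eta(t) = \eta_{r-1} - at$. The continuous function $J$ satisfies $J(t_r) = J_r$. It also satisfies $J(0) = J_{r-1}$, because the summand $H_{r-1}'$ does not affect the Green function at the site $1$. By Theorem~\ref{thm:lower}, the supremum in the proposition is at most $e^{-cN_r\eta(t)}$. By~\eqref{eq:heights}, the quantity $N_r\, \eta(t)^{-p}\, e^{-cN_r\eta(t)}$ is bounded uniformly in $r$ and $t$. As $J \geq 1$, we obtain $J' \le CJ/(N_r\eta(t)^2)$, and hence
\[
\log \frac{J_r}{J_{r-1}} \le \frac{C}{N_r} \int_0^{t_r} \frac{dt}{(\eta_{r-1} - at)^2} \le \frac{C}{aN_r\eta_r} \le C\, 2^{-\alpha r}.
\]
The right side is summable in $r$, and $J_0 \le 1 + \nu(Q)\, \eta_0^{-p} \le C$ by~\eqref{eq:heights}. Thus $J_n \le C$. The claim follows because $f^p \le 2^p(\chi(f) + a^{-p})$ for $f \geq 0$ and $\nu$ dominates Lebesgue measure on $W$.
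\end{proof}

\section{Proofs of the Main Results}\label{sec:proof}
We begin in finite volume, where an eigenfunction with a large entry would produce a peak in the Green function that Theorem~\ref{thm:Lp} rules out.

\begin{proof}[Proof of Theorem~\ref{thm:eigenfunctions}]
We may assume $\theta < 1$. Let $\eta = N_n^{-1+\theta}$. If $\lambda \in W$ is an eigenvalue and $|E - \lambda| \le \eta$, then $\im G_n(x, E+i\eta) \geq |\psi_\lambda(x)|^2/(2\eta)$. Consequently,
\[
\max_{\lambda \in W \cap \sigma(H_n)} \|\psi_\lambda\|_\infty^{2p} \le (2\eta)^{p-1} \sum_{x \in B_n} \int_{W + [-1,1]} \big( \im G_n(x, E+i\eta) \big)^p\, dE.
\]
By Theorem~\ref{thm:Lp}, the expectation of the right side is at most $CN_n^2\eta^p$. Markov's inequality bounds the probability in question by $CN_n^{2-\theta p}$, and $p$ can be taken arbitrarily large.
\end{proof}

To pass to the infinite volume, we use an observation from~\cite{vSW}. The expected norm of a GOE matrix is bounded uniformly in its size~\cite[Section~2.3]{Tao}, so $T = \sum_r \sqrt{t_r}\, \Phi_{r,r}$ almost surely converges in norm. The difference $H - T$ is a direct sum of finite matrices on the sets $B_0$ and $B_r \setminus B_{r-1}$, $r \geq 1$. Hence $H$ is essentially self-adjoint on the finitely supported functions. For such a function $\phi$ and large $n$,
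\[
(H - H_n)\phi = \sum_{r > n} \sqrt{t_r}\, \Phi_{r,r}\, \phi \longrightarrow 0,
\]
where $H_n$ is extended by zero. Convergence on a core implies strong resolvent convergence~\cite[Theorem~VIII.25]{RS}. Almost surely, therefore, $G_n(x,z) \to G(x,z) = \langle \delta_x, (H-z)^{-1} \delta_x \rangle$ for all $x \in \nn$ and $z \in \cp$. What remains is the usual $L^p$ criterion for absolute continuity~\cite{Simon,Klein}.

\begin{proof}[Proof of Theorem~\ref{thm:measures}]
Fix $x$, a bounded open interval $I$, and $p \geq 4$. We apply Fatou's lemma to Theorem~\ref{thm:Lp}, first as $n \to \infty$ with $\eta = 1/j$ fixed and then as $j \to \infty$. This gives
\[
\liminf_{j \to \infty} \int_I \big( \im G(x, E + i/j) \big)^p\, dE < \infty \qquad \text{almost surely.}
\]
The measures $\pi^{-1} \im G(x, E+i/j)\, dE$ converge weakly to $\mu_x$. By H\"older's inequality, integration against $\mu_x$ is thus a bounded functional on $C_c(I)$ in the norm of $L^{p/(p-1)}(I)$. So $\mu_x$ has a density in $L^p(I)$. Countably many choices of $x$, $I$ and $p$ prove the first assertion.

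For the second, take $I \supset W + [-1,1]$ and $p \geq 1/\theta$. If $E \in W$ and $\eta \le 1$, H\"older's inequality gives $\mu_x(E-\eta, E+\eta) \le C_x \eta^{1-1/p} \le C_x \eta^{1-\theta}$. For $\eta > 1$ it suffices that $\mu_x(\rr) = 1$.
\end{proof}

For the local statistics we need the following special case of~\cite[Theorem~2.2]{LSY}, which is stated there for diagonal matrices and a window centered at zero. For a real symmetric matrix $A$, let $S_A$ be the normalized trace of its resolvent. Let $M_A$ and $\varrho_A$ be defined like $M$ and $\varrho_n$, with the empirical eigenvalue measure of $A$ and a time $t$ in place of $\rho_{n-1}$ and $t_n$.

\begin{proposition}[\cite{LSY}]\label{prop:LSY}
Fix $E \in \rr$ and $\kappa > 0$, and let $\eta_* = N^{-1/2+2\kappa}$ and $N^\kappa \eta_* \le t \le N^{-3\kappa}$. Consider a sequence of deterministic real symmetric $N \times N$ matrices $A$ with $\|A\| \le N^2$ and
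\[
c \le \im S_A(z) \le C \qquad \text{for } |\re z - E| \le N^{-\kappa} \text{ and } \eta_* \le \im z \le 10.
\]
Then the eigenvalues of $A + \sqrt{t}\,\Phi$ satisfy $\ee\, \Xi(O,\varrho_A) \to \Xi_{\mathrm{GOE}}(O)$ for every $O \in C_c^\infty(\rr^k)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:localstats}]
Let $N = N_n$ be large, $t = t_n$ and $A = H_{n-1} \oplus H_{n-1}'$. Since $-1 < \epsilon < -1/2$, the condition on $t$ in Proposition~\ref{prop:LSY} holds for small $\kappa$. The function $m = \ee S_A$ is the Stieltjes transform of $\rho_{n-1}$. By Theorem~\ref{thm:lower}, $\rho_{n-1} \geq c$ on $[E-3,E+3]$ and $\rho_{n-1} \le 1$ everywhere. So $\im m \le \pi$ on $\cp$, and $\im m \geq c$ on $[E-2,E+2] + i(0,10]$.

By interlacing, changing one of the independent vectors $(A_{xy})_{y \geq x}$ changes $S_A(z)$ by at most $C/(N \im z)$. McDiarmid's inequality~\cite{McDiarmid} then gives
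\[
\pp\big( |S_A(z) - m(z)| > N^{-\kappa}/2 \big) \le 4 e^{-cN^{2\kappa}}, \qquad z \in \Omega = [E-2,E+2] + i[\eta_*,10].
\]
Both functions are $N$-Lipschitz on $\Omega$. By a union bound over a grid and the Gaussian tails of the entries, the event
\[
\mathcal{G} = \Big\{ \sup_\Omega |S_A - m| \le N^{-\kappa} \text{ and } \|A\| \le N^2 \Big\}
\]
fails with a probability smaller than any power of $1/N$. Proposition~\ref{prop:LSY} applies to every sequence of matrices in $\mathcal{G}$. Hence $\ee[\Xi(O,\varrho_A) \,|\, A] \to \Xi_{\mathrm{GOE}}(O)$ uniformly on $\mathcal{G}$.

It remains to compare $\varrho_A$ with $\varrho_n$. Let $z = E + i\eta$ with $0 < \eta \le t$, and put $w = z + tM(z)$, so that $M(z) = m(w)$. The imaginary part of~\eqref{eq:fc} gives $t \int |\lambda - w|^{-2} \rho_{n-1}(\lambda)\, d\lambda \le 1$. By Cauchy--Schwarz, $|w - z| \le \sqrt{t}$, and the bounds on $\im m$ now show that $\im M(z) \geq c$ and $ct \le \im w \le Ct$. The function $U(\zeta) = \zeta - tm(\zeta)$ satisfies $U(w) = z$ and
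\[
\re U'(w) \geq t \int \Big( \frac{1}{|\lambda - w|^2} - \re \frac{1}{(\lambda - w)^2} \Big) \rho_{n-1}(\lambda)\, d\lambda
= 2t \int \frac{(\im w)^2}{|\lambda - w|^4}\, \rho_{n-1}(\lambda)\, d\lambda \geq c.
\]
Also $|U''| \le C/t$ within distance $\frac12 \im w$ of $w$. On the circle $|\zeta - w| = tN^{-\kappa/2}$, which lies in $\Omega$, it follows that on $\mathcal{G}$
\[
|U(\zeta) - z| \geq ctN^{-\kappa/2} > t\, |S_A(\zeta) - m(\zeta)|.
\]
By Rouch\'e's theorem, the equation $\zeta - tS_A(\zeta) = z$ has a solution inside this circle, and by uniqueness this solution is $z + tM_A(z)$. Thus $|M_A(z) - M(z)| \le N^{-\kappa/2}$. Letting $\eta \downarrow 0$ yields $|\varrho_A - \varrho_n| \le N^{-\kappa/2}$ and $\varrho_n \geq c$.

Choose a nonnegative $\tilde{O} \in C_c^\infty(\rr^k)$ equal to one on a sufficiently large ball. On $\mathcal{G}$,
\[
|\Xi(O,\varrho_n) - \Xi(O,\varrho_A)| \le CN^{-\kappa/2}\, \Xi(\tilde{O},\varrho_A),
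\]
and the conditional expectation of the right side tends to zero uniformly, by the convergence above applied to $\tilde{O}$. The complement of $\mathcal{G}$ is negligible because $|\Xi(O,\varrho_n)| \le CN^k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AENSS}
M.~Aizenman, A.~Elgart, S.~Naboko, J.~H. Schenker, and G.~Stolz.
\newblock Moment analysis for localization in random Schr\"odinger operators.
\newblock {\em Invent. Math.}, 163:343--413, 2006.

\bibitem{AM}
M.~Aizenman and S.~Molchanov.
\newblock Localization at large disorder and at extreme energies: an elementary derivation.
\newblock {\em Comm. Math. Phys.}, 157:245--278, 1993.

\bibitem{AW}
M.~Aizenman and S.~Warzel.
\newblock Resonant delocalization for random Schr\"odinger operators on tree graphs.
\newblock {\em J. Eur. Math. Soc.}, 15:1167--1222, 2013.

\bibitem{Biane}
P.~Biane.
\newblock On the free convolution with a semi-circular distribution.
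\newblock {\em Indiana Univ. Math. J.}, 46:705--718, 1997.

\bibitem{BS}
E.~Bogomolny and M.~Sieber.
\newblock Power-law random banded matrices and ultrametric matrices: Eigenvector distribution in the intermediate regime.
\newblock {\em Phys. Rev. E}, 98:042116, 2018.

\bibitem{Dyson}
F.~J. Dyson.
\newblock Existence of a phase-transition in a one-dimensional Ising ferromagnet.
\newblock {\em Comm. Math. Phys.}, 12:91--107, 1969.

\bibitem{FYY}
J.~Fan, F.~Yang, and J.~Yin.
\newblock Localization lengths of power-law random band matrices.
\newblock Preprint, arXiv:2604.12248, 2026.

\bibitem{FOR}
Y.~V. Fyodorov, A.~Ossipov, and A.~Rodriguez.
\newblock The Anderson localization transition and eigenfunction multifractality in an ensemble of ultrametric random matrices.
\newblock {\em J. Stat. Mech.}, 2009:L12001, 2009.

\bibitem{HM}
P.~D. Hislop and P.~M\"uller.
\newblock A lower bound for the density of states of the lattice Anderson model.
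\newblock {\em Proc. Amer. Math. Soc.}, 136:2887--2893, 2008.

\bibitem{JS}
H.~Jiang and Y.~Shi.
\newblock All-disorder localization for the one-dimensional Anderson model with power-law hopping.
\newblock Preprint, arXiv:2611.02724, 2026.

\bibitem{Klein}
A.~Klein.
\newblock Extended states in the Anderson model on the Bethe lattice.
\newblock {\em Adv. Math.}, 133:163--184, 1998.

\bibitem{LSY}
B.~Landon, P.~Sosoe, and H.-T. Yau.
\newblock Fixed energy universality of Dyson Brownian motion.
\newblock {\em Adv. Math.}, 346:1137--1332, 2019. arXiv:1609.09011.

\bibitem{Littlewood}
J.~E. Littlewood.
\newblock On inequalities in the theory of functions.
\newblock {\em Proc. London Math. Soc. (2)}, 23:481--519, 1925.

\bibitem{McDiarmid}
C.~McDiarmid.
\newblock On the method of bounded differences.
\newblock In {\em Surveys in Combinatorics, 1989}, pages 148--188. Cambridge University Press, 1989.

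\bibitem{PRBM}
A.~D. Mirlin, Y.~V. Fyodorov, F.-M. Dittes, J.~Quezada, and T.~H. Seligman.
\newblock Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices.
\newblock {\em Phys. Rev. E}, 54:3221--3230, 1996.

\bibitem{OpenAI}
OpenAI.
\newblock Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{Pastur}
L.~A. Pastur.
\newblock On the spectrum of random matrices.
\newblock {\em Theoret. and Math. Phys.}, 10:67--74, 1972.

\bibitem{RS}
M.~Reed and B.~Simon.
\newblock {\em Methods of Modern Mathematical Physics I: Functional Analysis}.
\newblock Academic Press, revised edition, 1980.

\bibitem{Simon}
B.~Simon.
\newblock $L^p$ norms of the Borel transform and the decomposition of measures.
\newblock {\em Proc. Amer. Math. Soc.}, 123:3749--3755, 1995.

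\bibitem{Tao}
T.~Tao.
\newblock {\em Topics in Random Matrix Theory}.
\newblock American Mathematical Society, 2012.

\bibitem{vSW18}
P.~von Soosten and S.~Warzel.
\newblock The phase transition in the ultrametric ensemble and local stability of Dyson Brownian motion.
\newblock {\em Electron. J. Probab.}, 23:1--24, 2018.

\bibitem{vSW}
P.~von Soosten and S.~Warzel.
\newblock Delocalization and continuous spectrum for ultrametric random operators.
\newblock {\em Ann. Henri Poincar\'e}, 20:2877--2898, 2019. arXiv:1811.10517.

\bibitem{vSW19}
P.~von Soosten and S.~Warzel.
\newblock Non-ergodic delocalization in the Rosenzweig-Porter model.
\newblock {\em Lett. Math. Phys.}, 109:905--922, 2019.

\bibitem{Wegner}
F.~Wegner.
\newblock Bounds on the density of states in disordered systems.
\newblock {\em Z. Phys. B}, 44:9--15, 1981.

\bibitem{YY}
H.-T. Yau and J.~Yin.
\newblock Delocalization of one-dimensional random band matrices.
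\newblock Preprint, arXiv:2501.01718, 2025.

\end{thebibliography}
\end{document}
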